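\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\Db}{\mathrm{D}^{\mathrm b}}
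\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}

\title[Matching bundles and Fano Lagrangians]{Matching bundles on Hilbert schemes and Fano Lagrangians in hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct objects on Hilbert schemes of $2k$ points on K3 surfaces by summing over perfect matchings. For every $k\geqslant 2$, they lead to rigid stable atomic bundles whose extended Mukai vector has positive square, and to a Lagrangian Fano manifold of index $3$ in the general member of a $20$-dimensional family of polarised hyperk\"ahler manifolds of $K3^{[2k]}$-type. The series begins with the cubic fourfold in the Lehn--Lehn--Sorger--van Straten eightfold. Its next term realises the general Peskine sixfold as a Lagrangian submanifold of a hyperk\"ahler twelvefold.
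\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Background}

Let $S$ be a smooth complex projective surface. Krug, Reede and Zhang \cite{KRZ} obtain stable bundles on the Hilbert scheme $S^{[n]}$ by inducing box products from Young subgroups of $\sym_n$. When $S$ is a K3 surface, they raise the problem of deciding which of these bundles are modular. Behind this lies a more general question: which constructions on $S^{[n]}$ survive when $S^{[n]}$ is deformed to a hyperk\"ahler manifold that is no longer a Hilbert scheme?

The best behaved objects in this respect are the \emph{atomic} ones \cite{Bec,Mar}; see \cite{OG} for a survey. They occur mainly as vector bundles and as sheaves on Lagrangian submanifolds, and derived equivalences can exchange the two kinds. Atomic objects whose extended Mukai vector has positive square are the analogue of moving curves on a K3 surface. They include Bottini's bundles, which are parametrised by O'Grady's tenfolds \cite{Bot}. Their geometric source is the Lagrangian submanifolds of \emph{general} polarised hyperk\"ahler manifolds, and these are scarce. In $K3^{[n]}$-type with $n\geqslant 2$, the examples that we know from the literature are attached to cubic fourfolds or to Gushel--Mukai varieties, or are fixed loci of involutions; see \cite{GL,FMOS}.

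A basic example is the cubic fourfold inside the hyperk\"ahler eightfold of \cite{LLSvS}. In this paper we show that it is the first term of an infinite series which comes from Hilbert schemes. The later terms are not fixed loci of involutions.

\subsection{Construction}

Let $n=2k$. We replace the Young subgroups by the stabiliser $\fB_k=\sym_2\wr\sym_k\leqslant\sym_n$ of the perfect matching $\{1,2\},\dots,\{n-1,n\}$. To an $\sym_2$-equivariant sheaf $K$ on $S\times S$ we associate
\[
G_k(K)\coloneqq\Ind_{\fB_k}^{\sym_n}\bigl(K^{\boxtimes k}\bigr),\qquad F_k(K)\coloneqq\Psi\bigl(G_k(K)\bigr),
\]
where $\Psi\colon\Db_{\sym_n}(S^n)\to\Db(S^{[n]})$ is the equivalence of Bridgeland--King--Reid and Haiman \cite{BKR,Hai}. We call $F_k(K)$ the \emph{matching object} of $K$.

From now on, $S$ is a K3 surface with an antisymplectic involution $\iota$ and quotient map $f\colon S\to Y$. We use the structure sheaf of the graph $\Gamma$ of $\iota$, together with its Fourier--Mukai transforms. Suitable transforms give vector bundles on $S^{[n]}$. The object $F_k(\cO_\Gamma)$ itself lives over the Lagrangian subvariety
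\[
Y^{(k)}\hookrightarrow S^{(n)},\qquad \textstyle\sum y_a\mapsto\sum f^*y_a
\]
of the symmetric product. The main case is the \emph{double plane}, where $Y=\PP^2$ and we put $H=f^*\cO(1)$.

\subsection{Main results}

We write $H^2(S^{[n]},\ZZ)=H^2(S,\ZZ)\oplus\ZZ\delta$, where $2\delta$ is the class of the exceptional divisor. The Beauville--Bogomolov form is denoted by $q$, so that $q(\delta)=2-2n$. Our first result concerns the bundles.

\begin{theorem}[Theorem \ref{thm:bundle}]\label{main:bundle}
Let $S$ be a double plane with $\Pic S=\ZZ H$, and let $d\geqslant 4$ be even. There is a vector bundle $K_d$ on $S\times S$ such that, for every $k\geqslant 1$, the matching object $F=F_k(K_d)$ is a vector bundle on $S^{[n]}$ which is slope stable for a suitable polarisation and satisfies
\[
\Ext^1(F,F)=0,\qquad \Ext^2(F,F)\cong\CC.
\]
It is atomic, and its extended Mukai vector, normalised to have rank one, has square
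\[
\frac{4n-13}{(2n-2)\,d^2}.
\]
\end{theorem}

On a K3 surface, a stable bundle is rigid exactly when its Mukai vector has negative square. Here the square is positive as soon as $k\geqslant 2$. This suggests that $Y^{(k)}$ should survive in a family of \emph{polarised} manifolds. Our principal result is that it does survive, and that it becomes smooth. We prove this for every involution. Put
\begin{equation}\label{eq:Lambda}
\Lambda\coloneqq\Bigl\{f^*\gamma+\frac{\gamma\cdot K_Y}{2n-2}\,\delta\ \Big|\ \gamma\in H^2(Y,\QQ)\Bigr\}\subset H^2(S^{[n]},\QQ),
\end{equation}
and let $\Def(S^{[n]},\Lambda)$ be the space of deformations on which $\Lambda$ stays of type $(1,1)$.

\begin{theorem}[Theorem \ref{thm:lagr}]\label{main:lagr}
For every $(S,\iota)$ and every $k\geqslant 1$, the pair $Y^{(k)}\subset S^{(n)}$ has a flat deformation $L_t\subset X_t$ over a disc such that, for $t\neq 0$, the space $X_t$ is a hyperk\"ahler manifold in $\Def(S^{[n]},\Lambda)$ and $L_t$ is a connected Lagrangian submanifold. For very general $t$, the submanifold $L_t$ follows all small deformations of $X_t$ in $\Def(S^{[n]},\Lambda)$.
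\end{theorem}

For a double plane, $\Lambda$ has rank one, and we obtain the series announced above. Recall that the \emph{Peskine variety} of a trivector $\tau\in\bigwedge^3(\CC^{10})^\vee$ is the locus of those $[v]\in\PP^9$ for which $\tau(v,-,-)$ has rank at most $6$. For general $\tau$ it is a Fano sixfold \cite{DFMR}. The same trivectors define the hyperk\"ahler fourfolds of Debarre and Voisin \cite{DV}.

\begin{theorem}[Theorems \ref{thm:fano} and \ref{thm:peskine}]\label{main:fano}
Let $n=2k\geqslant 4$ and $g=\gcd(3,n-1)$. The moduli space of polarised manifolds $(X,h)$ of $K3^{[n]}$-type with
\[
q(h)=\frac{(2n-2)(4n-13)}{g^2},\qquad \operatorname{div}(h)=\frac{2n-2}{g}
\]
has a $20$-dimensional component whose general member contains a Lagrangian Fano manifold of index $3$ and degree $(2k-1)!!$. For $k=2$ it is a cubic fourfold, and for $k=3$ it is a Peskine sixfold. Conversely, the general Peskine sixfold is a Lagrangian submanifold of a manifold of $K3^{[6]}$-type with a polarisation of square $110$ and divisibility $10$.
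\end{theorem}

The case $k=2$ is known \cite{LLSvS}. The closest earlier result in higher dimension is due to Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS}. For polarisations of square $2$ and divisibility $2$, which forces $4\mid n$, they find a Fano manifold of index $3$ in the fixed locus of the associated involution. Their families and ours differ for all $k\geqslant 3$; see Remark \ref{rem:noinv}. Two known degenerations pointed to the double plane: the determinantal cubic $(\PP^2)^{(2)}$ \cite{Has} and the $\mathrm{SL}_3$-invariant trivector on $\Sym^3\CC^3$ \cite{DHOV} are both related to K3 surfaces of degree $2$.

The proof of Theorem \ref{main:lagr} extends Voisin's deformation theory of Lagrangian submanifolds \cite{Voi} to the singular pair $Y^{(k)}\subset S^{(n)}$. Locally, the symmetric product deforms to products of the Calogero--Moser spaces studied by Wilson \cite{Wil}. The main point is to find a smooth Lagrangian in these spaces for points which collide on the branch curve of $f$. The matrix equation that we use for this was suggested by the BKP reduction of the KP hierarchy, in which Calogero--Moser particles also come in pairs; compare \cite{Zab}.

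\subsection{Structure of the paper}

Section \ref{sect:match} introduces the matching objects and studies that of the graph. Theorem \ref{main:bundle} is proved in Section \ref{sect:stab}, on which the later sections do not depend. Section \ref{sect:local} constructs the local models, and Section \ref{sect:global} glues them to prove Theorem \ref{main:lagr}. Theorem \ref{main:fano} is deduced in Section \ref{sect:fano}.

\section{Matching objects}\label{sect:match}

In this section we define the matching objects. For the graph of the involution, we then compute the self-extensions in low degrees and describe the support.

\subsection{Definition}

We write $X=S^{[n]}$ and $\bar X=S^{(n)}$, with Hilbert--Chow morphism $\mu\colon X\to\bar X$. A symplectic form $\sigma_S$ on $S$ induces one on $X$, denoted by $\sigma$. The surface $Y$ is smooth, and
\[
H^1(Y,\cO_Y)=H^2(Y,\cO_Y)=0,\qquad f_*\cO_S\cong\cO_Y\oplus\omega_Y.
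\]
We use the version of $\Psi$ in \cite[Section 1.1]{KRZ}: pull back to the isospectral Hilbert scheme, push forward to $X$, and take invariants. It sends vector bundles to vector bundles of the same rank \cite[Lemma 1.1]{KRZ}.

\begin{definition}
Let $K$ be an $\sym_2$-equivariant sheaf on $S\times S$. We equip $K^{\boxtimes k}$ with its natural $\fB_k$-linearisation and set $G_k(K)=\Ind_{\fB_k}^{\sym_n}K^{\boxtimes k}$. The \emph{matching object} of $K$ is $F_k(K)=\Psi(G_k(K))$.
\end{definition}

As a sheaf, $G_k(K)=\bigoplus_M K_M$. Here $M$ runs through the $(2k-1)!!$ perfect matchings of $\{1,\dots,n\}$, and $K_M$ has one factor $K$ for each pair in $M$.

An autoequivalence $\Phi$ of $\Db(S)$ induces autoequivalences $\Phi^{\boxtimes n}$ of $\Db(S^n)$ and of $\Db_{\sym_n}(S^n)$, whose kernel is the $n$-th box power of the kernel of $\Phi$; see \cite{Plo}. If $\Phi^{\boxtimes 2}(K)$ is a sheaf, the K\"unneth formula gives
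\begin{equation}\label{eq:functorial}
\Phi^{\boxtimes n}\bigl(G_k(K)\bigr)\cong G_k\bigl(\Phi^{\boxtimes 2}(K)\bigr).
\end{equation}

\subsection{Self-extensions}

The transposition preserves $\Gamma\cong S$ and acts on it as $\iota$. A matching $M$ defines the submanifold $\Gamma_M\cong S^k$ of $S^n$ on which $x_b=\iota(x_a)$ for all $\{a,b\}\in M$. Then $G_k(\cO_\Gamma)=\bigoplus_M\cO_{\Gamma_M}$, with the natural action of $\sym_n$.

\begin{proposition}\label{prop:ext}
For $i=0,1,2$, the space $\Ext^i_{\sym_n}(G_k(\cO_\Gamma),G_k(\cO_\Gamma))$ has dimension $1$, $0$, $b_2(Y)$, respectively. Moreover, $\Hom(\cO_{\Gamma_M},\cO_{\Gamma_{M'}})=0$ for $M\neq M'$.
\end{proposition}

\begin{proof}
The space in question is a direct sum over the $\sym_n$-orbits of pairs $(M,M')$. The summand consists of the invariants of the stabiliser of $(M,M')$ in $\Ext^i(\cO_{\Gamma_M},\cO_{\Gamma_{M'}})$.

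Let $M=M'$. The graph $\Gamma$ is Lagrangian for the $\sym_2$-invariant symplectic form on $S\times S$, so its normal bundle is equivariantly isomorphic to $\Omega_S$. The local-to-global spectral sequence for $\Ext^*(\cO_\Gamma,\cO_\Gamma)$ thus has the terms $H^p(S,\Omega_S^j)$. It degenerates because they all have even total degree. By the K\"unneth formula, the $\fB_k$-invariants in degrees $0,1,2$ have dimensions $1$, $0$ and $\dim H^2(S,\CC)^\iota=b_2(Y)$.

Let $M\neq M'$, and let $c<k$ be the number of cycles of the graph $M\cup M'$, where a common edge counts as a cycle. All cycles have even length, so the scheme $Z=\Gamma_M\cap\Gamma_{M'}$ is isomorphic to $S^c$. It has codimension $2(k-c)$ in $\Gamma_{M'}$. Hence $\cE xt^i(\cO_{\Gamma_M},\cO_{\Gamma_{M'}})$ vanishes for $i<2(k-c)$, and is canonically $\omega_Z\otimes\omega_{\Gamma_{M'}}^{-1}$ for $i=2(k-c)$.

It remains to exclude invariants in degree $2$ when $c=k-1$. We may assume that $M$ contains $\{1,2\},\{3,4\}$, that $M'$ contains $\{1,4\},\{2,3\}$, and that the other pairs agree. The permutation $(1\,2)(3\,4)$ fixes both matchings. On $\Gamma_{M'}\cong S^k$ it exchanges the coordinates $x_1$ and $x_2$, so it fixes the volume form. On $Z\cong S^{k-1}$ it acts as $\iota$ on one factor, so it negates the volume form. It therefore acts as $-1$ on the line $H^0(Z,\omega_Z\otimes\omega_{\Gamma_{M'}}^{-1})$.
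\end{proof}

\subsection{The support}

The image of $\Gamma_M$ in $\bar X$ is $L_0\coloneqq Y^{(k)}$. The map $L_0\to\bar X$ is a closed embedding. Indeed, the functions on an affine symmetric product are generated by power sums, and the power sum of $f^*g$ restricts to twice the power sum of $g$.

Let $L^\circ\subset L_0$ be the open set of reduced cycles. It embeds into $X$ by $Z\mapsto f^{-1}(Z)$. Since $\iota^*\sigma_S=-\sigma_S$, this makes $L^\circ$ a locally closed Lagrangian submanifold of $X$. The diagonals of $Y^k$ have codimension $2$ and $b_1(Y)=0$, so
\begin{equation}\label{eq:H2}
H^2(Y,\QQ)\cong H^2(L_0,\QQ)\cong H^2(L^\circ,\QQ).
\end{equation}
Note also that $H^i(L_0,\cO_{L_0})=0$ for $i>0$.

\begin{lemma}\label{lem:restriction}
The kernel of $H^2(X,\QQ)\to H^2(L^\circ,\QQ)$ is $\Lambda^\perp$.
\end{lemma}

\begin{proof}
Under \eqref{eq:H2}, a class $\alpha\in H^2(S,\QQ)$ restricts to $f_*\alpha$. The tautological bundle $\cO_S^{[n]}$ has first Chern class $-\delta$. It restricts to the tautological bundle of $\cO_Y\oplus\omega_Y$ on $L^\circ$, whose rational first Chern class is $K_Y$. Hence $\alpha+c\delta$ restricts to $f_*\alpha-cK_Y$. The product of this class with $\gamma$ equals the $q$-product of $\alpha+c\delta$ with the class displayed in \eqref{eq:Lambda}.
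\end{proof}

\section{Stability}\label{sect:stab}

In this section, $S$ is a double plane with $\Pic S=\ZZ H$, and $d\geqslant 4$ is even. We transform $\cO_\Gamma$ into a vector bundle, and then prove that its matching object is stable and atomic.

\subsection{A symmetric kernel}

Let $T$ be the autoequivalence of $\Db(S)$ whose kernel is the ideal sheaf $I_\Delta$ of the diagonal; it is a shift of the spherical twist along $\cO_S$. We set
\[
\Phi\coloneqq T\bigl(-\otimes\cO_S(\tfrac d2H)\bigr),\qquad K_d\coloneqq\Phi^{\boxtimes 2}(\cO_\Gamma).
\]

\begin{lemma}\label{lem:kernel}
The object $K_d$ is a vector bundle of rank $d^2$, slope stable with respect to $H\boxtimes H$.
\end{lemma}

\begin{proof}
Its derived fibre at $(x,y)$ is $R\Gamma(S,I_x\otimes^LI_{\iota y}(dH))$. For $x\neq\iota y$, the tensor product $I_x\otimes^LI_{\iota y}$ is the ideal of the two points. For $x=\iota y$, it is an extension of $I_x^2$ by a skyscraper sheaf. As $dH$ is very ample, the higher cohomology vanishes in both cases. So $K_d$ is locally free of rank $\chi(\cO_S(dH))-2=d^2$.

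The restriction $E$ of $K_d$ to $\{x\}\times S$ is $T(I_{\iota x}(dH))$. It is simple, with primitive isotropic Mukai vector $(d^2,-dH,1)$. On a K3 surface of Picard rank one, such a bundle is Gieseker stable \cite[Proposition 3.14]{Muk}. Suppose that it is not slope stable. Then its slope stable factors have Mukai vectors $v_a=(l_ad,-l_aH,s_a)$ with $0<l_a<d$ and $\sum s_a=1$. For a factor with $s_a\geqslant1$ we get
\[
v_a^2=2l_a(l_a-ds_a)\leqslant-2(d-1)<-2,
\]
which is impossible. Hence $K_d$ is slope stable on the fibres of both projections. The slope of a subsheaf of $K_d$ is a fixed positive multiple of the sum of its slopes on general fibres of the two projections. The claim follows.
\end{proof}

\begin{proposition}\label{prop:stable}
The object $F=F_k(K_d)$ is a vector bundle of rank $r=(2k-1)!!\,d^n$. It is slope stable for some ample class on $X$, and $\Ext^1(F,F)=0$, $\Ext^2(F,F)\cong\CC$.
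\end{proposition}

\begin{proof}
The first claim follows from Lemma \ref{lem:kernel}. The last one follows from \eqref{eq:functorial} and Proposition \ref{prop:ext}, since $b_2(\PP^2)=1$.

The bundle $K_d^{\boxtimes k}$ carries the product of Hermite--Einstein metrics and is simple, so it is slope stable for $H^{\boxtimes n}$. By the second part of Proposition \ref{prop:ext}, the summands $(K_d)_M$ are pairwise non-isomorphic. These are the hypotheses of \cite[Lemma 2.2]{KRZ}, which shows that $G_k(K_d)$ is equivariantly slope stable. Away from the diagonals, $G_k(K_d)$ is the pull-back of $F$. Therefore $F$ is slope stable for the nef class $H$ on $X$ by \cite[Lemma 2.5]{KRZ}. This persists for nearby ample classes; see \cite[Section 4]{Sta} or the proof of \cite[Theorem 2.9]{KRZ}.
\end{proof}

\subsection{The extended Mukai vector}

We recall what we need from \cite[Theorem 1.3 and Section 3]{Bec} and \cite{Mar}. The extended Mukai lattice $\QQ\alpha\oplus H^2(X,\QQ)\oplus\QQ\beta$ carries the form $\tilde q(a\alpha+\lambda+s\beta)=q(\lambda)-2as$. A sheaf $F$ of rank $r>0$ for which the obstruction map $\mathrm{HH}^2(X)\to\Ext^2(F,F)$ has rank one is atomic. It then has an extended Mukai vector $\tilde v(F)=\alpha+\lambda+s\beta$ with $\lambda=c_1(F)/r$. The projection of $v(F)=\mathrm{ch}(F)\sqrt{\mathrm{td}_X}$ to the subalgebra generated by $H^2(X,\QQ)$ is given by the $n$-th power of $\tilde v(F)$. Explicitly,
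\[
\int_Xv(F)\,e^\omega=\frac r{n!}\Bigl(\tfrac12q(\omega)+q(\lambda,\omega)+s\Bigr)^n\qquad\text{for }\omega\in H^2(X,\QQ).
\]
For $\cO_X$ one has $s=(n+3)/4$. Multiplying by $\sqrt{\mathrm{td}_X}=1+c_2/24+\cdots$, we obtain from these two facts
\begin{equation}\label{eq:RR}
\chi\bigl(F(NH)\bigr)=\frac r{n!}\Bigl(N^2+q(\lambda,H)N+s+\frac{n+3}4\Bigr)^n+O(N^{2n-3}).
\end{equation}

\begin{theorem}\label{thm:bundle}
The stable bundle $F=F_k(K_d)$ is atomic, and
\[
\tilde q\bigl(\tilde v(F)\bigr)=\frac{4n-13}{(2n-2)\,d^2}.
\]
\end{theorem}

\begin{proof}
The obstruction map is injective on $H^2(X,\cO_X)$, and its target has dimension one. So $F$ is atomic. We resolve $I_\Delta$ by the complex $\cO\to\cO_\Delta$. In equivariant $K$-theory this gives
\begin{equation}\label{eq:Kclass}
[K_d]=[H^0(\cO_S(dH))\otimes\cO]-[\cO(dH)\boxtimes\cO\oplus\cO\boxtimes\cO(dH)]+[\cO_\Gamma(dH)\otimes\mathrm{sgn}].
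\end{equation}
The transposition acts on $H^0(\cO_S(dH))=H^0(\cO_{\PP^2}(d))\oplus H^0(\cO_{\PP^2}(d-3))$ with eigenvalues $1$ and $-1$, hence with trace $3d$. Let $P(N)$ be the invariant part of the Euler characteristic of $K_d\otimes\cO_S(NH)^{\boxtimes2}$, and put $u=N^2+2$. By \eqref{eq:Kclass},
\begin{align*}
P(N)&=\tfrac12\bigl((d^2+2)u^2+3du\bigr)-(u+2dN+d^2)u+2N^2+O(N)\\
&=\frac{d^2}2\Bigl(N^2-\frac2dN+1+\frac3{2d}\Bigr)^2+O(N).
\end{align*}
The equivalence $\Psi$ sends $\cO_S(-NH)^{\boxtimes n}$ to $\cO_X(-NH)$. Hence $\chi(F(NH))=\binom{P(N)+k-1}{k}$ for $N\gg0$. Comparison with \eqref{eq:RR} gives
\[
q(\lambda,H)=-\frac2d,\qquad s=1+\frac3{2d}-\frac{n+3}4.
\]

By \cite[Proposition 4.3]{KRZ}, the coefficient of $-\delta$ in $c_1(F)$ is the dimension of the $(-1)$-eigenspace of $(1\,2)$ on the fibre of $G_k(K_d)$ at a general point of $\{x_1=x_2\}$. This transposition fixes only the matchings containing $\{1,2\}$, which form a proportion $1/(n-1)$ of all matchings. By \eqref{eq:Kclass}, its trace on the fibre of $K_d$ is $3d$. Its total trace is thus $\varepsilon r$ with $\varepsilon=3/(d(n-1))$. Therefore $\lambda=-\frac1dH-\frac{1-\varepsilon}2\delta$, and
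\[
q(\lambda)-2s=\frac2{d^2}-\frac{n-1}2(1-\varepsilon)^2-2-\frac3d+\frac{n+3}2=\frac2{d^2}-\frac9{(2n-2)d^2}.\qedhere
\]
\end{proof}

\begin{remark}
The traceless part of $\Ext^2(F,F)$ vanishes, so $\PP(F)$ extends to all small deformations of $X$. Moreover, $F$ is modular and projectively hyperholomorphic by \cite[Propositions 1.5 and 1.6]{Bec}.
\end{remark}

\section{Lagrangians in Calogero--Moser spaces}\label{sect:local}

In this section we smooth the local pieces of the pair $L_0\subset\bar X$. There are two kinds, according to whether the points of $Y$ collide away from the branch curve or on it.

\subsection{Calogero--Moser spaces}

Let $V$ be a vector space of dimension $e$. Consider the quadruples $(A,B,i,j)\in\End(V)^2\times V\times V^\vee$ satisfying
\begin{equation}\label{eq:CM}
[A,B]+ij=\nu\cdot\id
\end{equation}
for some $\nu\in\CC$. Let $\bar\cC_e$ be their affine quotient by $\GL(V)$, and let $\cC_e$ be the quotient of the open set where $i$ is a cyclic vector. We use the following standard facts; see \cite{Nak,Wil,GG}.
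\begin{itemize}
\item Over the $\nu$-line, $\cC_e$ is smooth and $\bar\cC_e$ is flat. The natural map $\cC_e\to\bar\cC_e$ is an isomorphism over $\nu\neq0$. Its fibre over $\nu=0$ is the Hilbert--Chow morphism $(\CC^2)^{[e]}\to(\CC^2)^{(e)}$.
\item The ring $\cO(\bar\cC_e)$ is generated by $\nu$ and the traces of words $W$ in $A$ and $B$. The functions $jWi$ vanish on the central fibre, so they are divisible by $\nu$.
\item The relative symplectic form on $\cC_e$ is induced by $-d\theta$, where $\theta=\tr(B\,dA)+j(di)$. By the Duistermaat--Heckman formula, its class is a universal non-zero constant times $\nu\, c_1(V)$. For $e\geqslant2$, its integral over the exceptional curve above a general singular point of $(\CC^2)^{(e)}$ is therefore $\kappa\nu$, with $\kappa\neq0$ independent of $e$.
\end{itemize}

For $\nu\neq0$ the pair $(A,B)$ is \emph{irreducible}. Indeed, if $0\neq V'\subsetneq V$ were invariant under $A$ and $B$, then $ij=\nu-[A,B]$ would have non-zero trace on both $V'$ and $V/V'$. This is impossible for an operator of rank at most one.

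\subsection{The unramified model}

The map
\[
(A,B,i,j)\mapsto(A^t,-B^t,j^t,i^t)
\]
defines an automorphism of $\bar\cC_m$ over the $\nu$-line. It changes the sign of $d\theta$, and on the central fibre it is induced by $(x,y)\mapsto(x,-y)$. We denote its graph by
\[
\cU_m\subset\bar\cC_m\times_\CC\bar\cC_m.
\]
It is flat over the $\nu$-line, and its fibres over $\nu\neq0$ are smooth and Lagrangian.

\subsection{The ramified model}

Now let $\dim V=2m$, and fix a symplectic form $\langle\ ,\ \rangle$ on $V$. We write $C^*$ for the adjoint of $C\in\End(V)$, and $u\otimes v$ for the operator $z\mapsto\langle v,z\rangle u$. Then
\[
(u\otimes v)^*=-v\otimes u,\qquad (u\otimes v)C=u\otimes C^*v,\qquad\tr(u\otimes v)=\langle v,u\rangle.
\]
For $\nu\neq0$, let $Z_\nu$ be the scheme of triples $(P,B,i)$ with $P^*=P$, $B^*=-B$ and
\begin{equation}\label{eq:BKP}
[P,B]+i\otimes Bi-Bi\otimes i=\nu\cdot\id.
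\end{equation}
Both sides of \eqref{eq:BKP} are self-adjoint, and taking traces shows that $Bi\neq0$. Such a triple gives a solution of \eqref{eq:CM} by
\begin{equation}\label{eq:BKPtoCM}
A=P+i\otimes i,\qquad j=2\langle Bi,-\rangle.
\end{equation}
Let $R_\nu$ be the image of $Z_\nu$ in the fibre of $\bar\cC_{2m}$ over $\nu$.

\begin{lemma}\label{lem:smoothmodel}
The set $R_\nu$ is a closed smooth Lagrangian subvariety.
\end{lemma}

\begin{proof}
We first show that the left side of \eqref{eq:BKP} is a submersion to the self-adjoint operators along $Z_\nu$. Let $\xi=\xi^*$ be orthogonal to the image of its differential under the trace form. Varying $P$, $B$ and $i$ in turn gives
\[
[B,\xi]=0,\qquad[\xi,P]=\xi i\otimes i+i\otimes\xi i,\qquad\xi Bi=0.
\]
The second equation says that $A\xi=\xi A^*$. So the image of $\xi$ is invariant under $A$ and $B$. By the third equation $\xi$ is not invertible, hence $\xi=0$. Thus $Z_\nu$ is smooth of pure dimension $\dim\Sp(V)+2m$.

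Next we recover the form $\langle\ ,\ \rangle$ from the quadruple. The skew-symmetric map $\Omega\colon V^\vee\to V$ with $\Omega\langle v,-\rangle=v$ satisfies
\begin{equation}\label{eq:Omega}
B\Omega+\Omega B^t=0,\qquad A\Omega-\Omega A^t=-2\,i\,i^t,\qquad\Omega j=2Bi.
\end{equation}
For an arbitrary solution of \eqref{eq:CM} with $\nu\neq0$, regard \eqref{eq:Omega} as an inhomogeneous linear system for a skew-symmetric $\Omega$. A solution of the homogeneous system has invariant image and kills $j\neq0$, so it vanishes. Hence the scheme $\tilde Z_\nu$ of all solutions $(A,B,i,j,\Omega)$ embeds as a closed subscheme into the scheme of quadruples.

Every solution $\Omega$ is invertible. Indeed, $\Omega\varphi=0$ implies $\Omega B^t\varphi=0$ and $\Omega A^t\varphi=2\varphi(i)i$. Applying $\varphi$ to the last equation and using skew-symmetry gives $\varphi(i)=0$. So $\ker\Omega$ is invariant under $A^t$ and $B^t$. As $i\neq0$ forces $\Omega\neq0$, the kernel vanishes.

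It follows that $\tilde Z_\nu=\GL(V)\times^{\Sp(V)}Z_\nu$ is smooth. The quadruples form a principal $\GL(V)$-bundle over the Calogero--Moser space. Therefore $R_\nu=\tilde Z_\nu/\GL(V)$ is closed and smooth of pure dimension $2m$. Finally, on $Z_\nu$ we have $\tr(B\,dP)=0$, and so
\[
\theta=\langle i,B\,di\rangle+\langle di,Bi\rangle+2\langle Bi,di\rangle=0.\qedhere
\]
\end{proof}

We need explicit points of $R_\nu$. Write $V$ as an orthogonal sum of planes $V_1,\dots,V_m$, where $V_a$ has a basis $i_a,w_a$ with $\langle w_a,i_a\rangle=1$. Put $i=\sum i_a$ and $w=\sum w_a$, and let $\epsilon_{ab}\colon V_b\to V_a$ be the map which matches the bases. Take distinct $x_1,\dots,x_m\in\CC$ and arbitrary $u_1,\dots,u_m,\nu\in\CC$. Let $P$ act on $V_a$ as $x_a$, and define the blocks of $B$ by
\begin{equation}\label{eq:chart}
B_{ab}=\frac{-\nu\,\epsilon_{ab}}{x_a-x_b}\quad(a\neq b),\qquad B_{aa}i_a=w_a+\beta_ai_a,\qquad B_{aa}w_a=u_ai_a-\beta_aw_a,
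\end{equation}
where $\beta_a=\nu\sum_{b\neq a}(x_a-x_b)^{-1}$. Then $B^*=-B$ and $Bi=w$. The $(a,b)$-block of $i\otimes w-w\otimes i$ is $\epsilon_{ab}$, so $[P,B]+\nu(i\otimes w-w\otimes i)=\nu\cdot\id$. Hence
\begin{equation}\label{eq:chart2}
\bigl(P+\nu\,i\otimes i,\ B,\ i,\ 2\nu\langle w,-\rangle\bigr)
\end{equation}
solves \eqref{eq:CM}. For $\nu\neq0$, acting by the scalar $\sqrt\nu\in\GL(V)$ shows that it is a point of $R_\nu$. For $\nu=0$, it is the point of $(\CC^2)^{[2m]}$ given by the union of the subschemes $\{x=x_a,\ y^2=u_a\}$.

Let $\cR_m\subset\bar\cC_{2m}$ be the closure of $\bigcup_{\nu\neq0}R_\nu$, with its reduced structure. In the next statement we apply the notation $L^\circ\subset L_0$ to $m$ points on the quotient of $\CC^2$ by $\iota(x,y)=(x,-y)$.

\begin{proposition}\label{prop:model}
The variety $\cR_m$ is flat over the $\nu$-line. Its fibres are $R_\nu$ for $\nu\neq0$, and the reduced scheme $L_0$ for $\nu=0$. In a neighbourhood of $L^\circ$, the inclusion $\cR_m\to\bar\cC_{2m}$ lifts to $\cC_{2m}$, and the lift extends the embedding $L^\circ\subset(\CC^2)^{[2m]}$.
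\end{proposition}

\begin{proof}
Flatness holds by construction. Scaling $(P,B,i,\nu)$ with weights $(2,2,1,4)$ induces a contracting $\CC^*$-action on $\cR_m$. In particular, $\bigcup R_\nu$ is closed over $\nu\neq0$, and every irreducible component of $\cR_m$ meets the central fibre in dimension $2m$.

We regard $\cO\coloneqq\cO(\cR_m)$ as a ring of functions on $\bigcup Z_\nu$, and claim that
\[
c(W)\coloneqq\langle i,Wi\rangle\in\nu\cO
\]
for all words $W$ in $A$ and $B$. Since $\langle i,P^li\rangle=0$ for all $l$, we have $A^li=P^li$ and $c(A^l)=0$. Furthermore, $c(BW)=-\frac12jWi\in\nu\cO$. Finally, \eqref{eq:CM} gives
\[
c(W_1ABW_2)-c(W_1BAW_2)=\nu\,c(W_1W_2)-c(W_1)\cdot jW_2i.
\]
So we can move a letter $B$ to the front, and the claim follows by induction on the length. Substituting $P=A-i\otimes i$ and expanding, we deduce that
\begin{equation}\label{eq:traces}
\tr W(P,B)-\tr W(A,B)\in\nu\cO.
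\end{equation}

For odd $b$ we have $\tr(P^aB^b)=0$, by taking adjoints. By \eqref{eq:traces}, the power sums of $x^ay^b$ with $b$ odd vanish on the scheme-theoretic central fibre. That fibre thus lies in the fixed point scheme of $\iota$ on $(\CC^2)^{(2m)}$.

For $s\in\CC$, the operator $P+sB^2$ is self-adjoint for a symplectic form, so its characteristic polynomial is a square. This is a closed condition. By \eqref{eq:traces}, every cycle in the central fibre is therefore mapped by $x+sy^2$ to a cycle on $\CC$ with even multiplicities. For general $s$, this shows that the fixed points of $\iota$ occur in the cycle with even multiplicity. Hence the central fibre is supported on $L_0$, and every component of $\cR_m$ contains $L_0$.

At a general point of $L_0$, the symmetric product is smooth, and the fixed point scheme coincides with $L_0$. So the central fibre is generically reduced, $\cR_m$ is smooth at this point, and $\cR_m$ is irreducible. As $L_0$ is normal, Hironaka's lemma \cite[Lemma III.9.12]{Har} shows that the central fibre is reduced.

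The quadruple \eqref{eq:chart2} defines a morphism from the space of parameters $(x_a,u_a,\nu)$ to $\cC_{2m}$, which induces a morphism to $\cR_m$. The latter is \'etale on the central fibres, hence \'etale near them by flatness. This gives the lift near the points of $L^\circ$ whose coordinates $x_a$ are distinct. The automorphisms $A\mapsto A+sB^2$ preserve $\cR_m$ and move any point of $L^\circ$ into this position. The local lifts glue, because they are unique over $\nu\neq0$.
\end{proof}

\section{Deformations of the matching Lagrangian}\label{sect:global}

In this section we prove Theorem \ref{main:lagr}. We deform the non-compact manifold $L^\circ$ order by order. Its complement in $L_0$ has codimension $2$, which will allow the local models to control the closure. We work in the analytic topology.

\subsection{The ambient family}

The germ $\Def(X,\Lambda)$ is smooth of dimension $21-b_2(Y)$. Since $\delta\notin\Lambda$, it contains discs $D$ through the origin which are transversal to the Hodge locus of $\delta$. We call such a disc \emph{general} if it is not contained in the Hodge locus of any rational class outside $\Lambda$. General discs exist, as there are only countably many loci to avoid. We fix one, and shrink it when necessary.

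Let $\cX\to D$ be the corresponding family, with a relative symplectic form $\sigma_t$ extending $\sigma$. Then
\begin{equation}\label{eq:period}
[\sigma_t]\in\Lambda^\perp\otimes\CC,
\end{equation}
and $\NS(X_t)_\QQ=\Lambda$ for all but countably many $t$. By transversality, we can choose the coordinate $t$ so that $\sigma_t$ has period $\kappa t$ on the exceptional curve above a general singular point of $\bar X$. Since $R^1\mu_*\cO_X=0$, the morphism $\mu$ extends to a morphism $\cX\to\bar\cX$ onto a flat deformation of $\bar X$; see \cite[Proposition 11.4]{KM}. We write $\cX_l$ and $\bar\cX_l$ for the reductions modulo $t^{l+1}$. Then $\cO_{\bar\cX_l}=\mu_*\cO_{\cX_l}$.

Let $p=\sum m_ay_a$ be a point of $L_0$, with the $y_a$ distinct. Near the points of $f^{-1}(y_a)$ we choose coordinates in which $\sigma_S=dx\wedge dy$ and $\iota$ is $(x,y)\mapsto(x,-y)$. This is clear if there are two such points. At a fixed point, we first linearise $\iota$. Then $\sigma_S=c(x,y)\,dx\wedge dy$ with $c$ even in $y$, and we replace $x$ by $\int_0^xc\,dx$. The \emph{model at $p$} is the product over the $\nu$-line of the families
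\[
\cR_{m_a}\subset\bar\cC_{2m_a}\quad(y_a\text{ a branch point}),\qquad\cU_{m_a}\subset\bar\cC_{m_a}\times_\CC\bar\cC_{m_a}\quad(\text{otherwise}),
\]
together with the resolution of the ambient space by the corresponding $\cC_e$. We set $\nu=t$.

\begin{lemma}\label{lem:ambient}
Near $\mu^{-1}(p)$, the formal symplectic deformation $(\cX_l)_l$ of $X$ is isomorphic to the resolved ambient space of the model, by an isomorphism which modulo $t$ is given by the chosen coordinates.
\end{lemma}

\begin{proof}
This is the argument of Kaledin and Verbitsky \cite{KV}. The fibre $\mu^{-1}(p)$ has a neighbourhood $M$ which is a product of Douady spaces of points on bidiscs. We have $H^i(M,\cO)=0$ for $i>0$. The space $H_2(M,\CC)$ has a basis consisting of one exceptional curve for each factor with at least two points. Both deformations have period $\kappa t$ on each of these curves.

Suppose that they are identified modulo $t^l$. By Darboux's theorem the identification extends locally to the next order, and its extensions form a torsor under the sheaf $\cO/\CC$ of symplectic vector fields. Up to sign, the class of this torsor in $H^1(M,\cO/\CC)\cong H^2(M,\CC)$ is the coefficient of $t^l$ in the difference of the periods. So it vanishes.
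\end{proof}

\subsection{Formal deformations}

For an open set $U\subset L_0$, let $\cS_l(U)$ be the set of flat deformations of $U\cap L^\circ$ inside $\cX_l$ on which the relative symplectic form vanishes. This defines a sheaf of sets $\cS_l$ on $L_0$.

The normal bundle of $L^\circ$ is $\Omega_{L^\circ}$. Hence a non-empty fibre of $\cS_l(U)\to\cS_{l-1}(U)$ is a torsor under the closed holomorphic $1$-forms on $U\cap L^\circ$. Such a form pulls back to an open subset of $Y^k$, extends over the diagonals by Hartogs' theorem, and locally has an invariant primitive. So this group of forms is
\begin{equation}\label{eq:hartogs}
H^0(U,\cO_{L_0}/\CC).
\end{equation}

\begin{lemma}\label{lem:rigid}
The maps $\cS_{l+1}\to\cS_l$ are surjective on stalks. Every $\fL\in\cS_l(L_0)$ determines a closed subspace $\bar\fL\subset\bar\cX_l$, compatibly with truncation, which near each point of $L_0$ is isomorphic as a deformation of $L_0$ to the Lagrangian of the model modulo $t^{l+1}$.
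\end{lemma}

\begin{proof}
By Proposition \ref{prop:model} and Lemma \ref{lem:ambient}, the model at $p$ gives compatible germs $\fL_l^{\mathrm{mod}}\in(\cS_l)_p$. For $g\in\cO_{\bar\cX,p}$, let $\xi_g$ be its relative Hamiltonian vector field. For $a\geqslant1$, the flow $\exp(t^a\xi_g)$ is a symplectic automorphism of every $\cX_l$ near $\mu^{-1}(p)$. It is the identity modulo $t$, and it descends to $\bar\cX_l$.

We claim that every $\fL\in(\cS_l)_p$ is the image of $\fL_l^{\mathrm{mod}}$ under a product of such flows. By induction, we may assume that the two agree modulo $t^l$. By \eqref{eq:hartogs}, they differ by $dg$ for some $g\in\cO_{L_0,p}$. As $L_0$ is a closed subspace of $\bar X$, we can extend $g$ to $\bar\cX$. Then one of the flows $\exp(\pm t^l\xi_g)$ removes the difference.

The claim implies surjectivity, because the model and the flows are defined to all orders. We define $\cO_{\bar\fL}$ as the image of $\cO_{\bar\cX_l}$ in the direct image of $\cO_\fL$. For the model, this recovers its Lagrangian, since that is flat with a reduced central fibre in which $L^\circ$ is dense. The claim gives the same description in general.
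\end{proof}

\begin{proposition}\label{prop:formal}
For $l\geqslant1$, every $\fL\in\cS_{l-1}(L_0)$ lifts to $\cS_l(L_0)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:rigid}, the local lifts form a torsor under $\cO_{L_0}/\CC$. The composition
\[
H^1(L_0,\cO_{L_0}/\CC)\to H^2(L_0,\CC)\to H^2(L^\circ,\CC)
\]
is injective, by $H^1(L_0,\cO_{L_0})=0$ and \eqref{eq:H2}. It suffices to show that the image $o\in H^2(L^\circ,\CC)$ of the class of the torsor vanishes.

Choose a good cover of $L^\circ$, and lifts $\fL_a$ on its members. By the relative Poincar\'e lemma, near $\fL_a$ the symplectic form on $\cX_l$ has a primitive $\theta_a$ with coefficients in the ideal of $\fL_a$. On overlaps we write $\theta_b-\theta_a=dg_{ab}$, with the constants chosen so that $g_{ab}$ vanishes on $\fL$. Then $g_{ab}|_{\fL_a}=t^l\gamma_{ab}$ for a function $\gamma_{ab}$ on $L^\circ$. We get the same function from any other local lift, because the coefficients of $dg_{ab}$ vanish along $L^\circ$.

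We have $t^ld\gamma_{ab}=\theta_b|_{\fL_a}$. By Cartan's formula, $d\gamma_{ab}$ is therefore, up to sign, the $1$-form by which $\fL_a$ and $\fL_b$ differ. So $\pm o$ is represented by $\gamma_{ab}+\gamma_{bc}+\gamma_{ca}$. On the other hand, the constants
\[
g_{ab}+g_{bc}+g_{ca}=t^l(\gamma_{ab}+\gamma_{bc}+\gamma_{ca})
\]
represent $\pm[\sigma_t]|_{L^\circ}$ modulo $t^{l+1}$. This class vanishes by \eqref{eq:period} and Lemma \ref{lem:restriction}.
\end{proof}

\subsection{Smooth Lagrangians}

We can now prove the main result of this section.

\begin{theorem}\label{thm:lagr}
Let $D\subset\Def(X,\Lambda)$ be a general disc. After shrinking $D$, there is a closed subspace $\cL\subset\bar\cX$, flat over $D$, with the following properties.
\begin{enumerate}
\item Its central fibre is $L_0=Y^{(k)}$. Modulo $t^3$ it is locally isomorphic to the models, as a deformation of $L_0$.
\item For $t\neq0$, the map $X_t\to\bar X_t$ is an isomorphism, and $L_t$ is a connected Lagrangian submanifold of $X_t$.
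\item For all but countably many $t$, the submanifold $L_t$ deforms with $X_t$ over a neighbourhood of $t$ in $\Def(X,\Lambda)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Only finitely many models occur, and their Lagrangians are smooth of relative dimension $n$ over $t\neq0$. So there is an $N\geqslant2$ such that, for each of them, $t^N$ lies in the $n$-th Fitting ideal of the sheaf of relative differentials.

Proposition \ref{prop:formal} and Lemma \ref{lem:rigid} give a formal section through $[L_0]$ of the relative Douady space of $\bar\cX/D$. By Artin's approximation theorem \cite{Art}, some holomorphic section agrees with it modulo $t^{N+1}$. Let $\cL$ be the corresponding family. It satisfies (1).

Let $J$ be the $n$-th Fitting ideal of $\Omega_{\cL/D}$. Fitting ideals commute with base change, so $t^N\in J+(t^{N+1})$ at every point of $L_0$. Hence $t^N\in J$ there. By properness, $L_t$ is smooth of dimension $n$ for small $t\neq0$. The same argument, with Lemma \ref{lem:ambient}, shows that $\bar X_t$ is smooth. The bimeromorphic morphism $X_t\to\bar X_t$ is then an isomorphism, because $K_{X_t}$ is trivial.

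By semicontinuity, $h^0(\cO_{L_t})=1$ and $h^2(\cO_{L_t})=0$. So the compact K\"ahler manifold $L_t$ is connected and has no holomorphic $2$-forms. This proves (2).

Let $\Lambda_t$ be the orthogonal complement of the kernel of $H^2(X_t,\QQ)\to H^2(L_t,\QQ)$. It is contained in $\NS(X_t)_\QQ$. By Voisin's theorem \cite{Voi}, $L_t$ follows all small deformations of $X_t$ on which $\Lambda_t$ stays of type $(1,1)$. This gives (3) whenever $\NS(X_t)_\QQ=\Lambda$.
\end{proof}

\begin{remark}
Transversality to the Hodge locus of $\delta$ is essential for smoothness. If we only deform the pair $(S,\iota)$, then $\nu$ vanishes identically and $L_t$ remains a symmetric product.
\end{remark}

\section{Fano Lagrangians}\label{sect:fano}

In this section, $S$ is the double cover of $Y=\PP^2$ branched along an arbitrary smooth sextic, and $k\geqslant2$. We determine the invariants of the pair $L_t\subset X_t$ and identify the first two cases.

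\subsection{Invariants}

By \eqref{eq:Lambda}, the space $\Lambda$ is spanned by $H-\frac3{2n-2}\delta$. The square of this class is $\frac{4n-13}{2n-2}$, which is the number we met in Theorem \ref{thm:bundle}. With $g=\gcd(3,n-1)$, its primitive integral multiple is
\[
h=\frac{(2n-2)H-3\delta}g,\qquad q(h)=\frac{(2n-2)(4n-13)}{g^2},\qquad\operatorname{div}(h)=\frac{2n-2}g.
\]

\begin{theorem}\label{thm:fano}
For small $t\neq0$, the manifold $L_t$ is Fano of index $3$. Its fundamental line bundle $\cO(1)$ is very ample, of degree $(2k-1)!!$, with $\binom{k+2}2$ sections. For very general $t$ the class $h$ is ample on $X_t$. A deformation of $L_t$ with the same properties is then a Lagrangian submanifold of every member of a dense Zariski open subset of the $20$-dimensional moduli component of $(X_t,h)$.
\end{theorem}

\begin{proof}
The bundle $\cO_{\PP^2}(1)^{\boxtimes k}$ descends to a line bundle $\cO(1)$ on $L_0$. It embeds $L_0$ into $\PP(\Sym^k\CC^3)$ as the Chow variety of products of linear forms, and its degree is $(2k)!/(2^kk!)=(2k-1)!!$. The variety $L_0$ is Gorenstein with $\omega_{L_0}=\cO(-3)$. For $j\geqslant0$ we have
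\begin{equation}\label{eq:sections}
H^0(L_0,\cO(j))=\Sym^kH^0(\PP^2,\cO(j)),\qquad H^{>0}(L_0,\cO(j))=0.
\end{equation}
By the exponential sequence, line bundles on $L_0$ extend uniquely to the germ of $\cL$ along $L_0$. So $\cO(1)$ extends, and $\omega_{\cL/D}=\cO(-3)$. By \eqref{eq:sections}, very ampleness and the number of sections persist. The index is exactly $3$, since $(2k-1)!!$ is not divisible by the $2k$-th power of any prime.

For very general $t$ we have $\NS(X_t)=\ZZ h$, with $h$ in the positive cone. So $h$ is ample by Huybrechts' projectivity criterion \cite{Huy}. By Theorem \ref{thm:lagr}(3), the deformations of $L_t$ exist over a non-empty analytic open subset of the moduli component. Relative Hilbert schemes with fixed Hilbert polynomial are of finite type, so they exist over a dense Zariski open subset.
\end{proof}

The first cases are as follows.
\[
\begin{array}{c|ccc|ccc}
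k&\dim X_t&q(h)&\operatorname{div}(h)&\dim L_t&\deg L_t&\text{span of }L_t\\\hline
2&8&2&2&4&3&\PP^5\\
3&12&110&10&6&15&\PP^9\\
4&16&266&14&8&105&\PP^{14}\\
5&20&54&6&10&945&\PP^{20}
\end{array}
\]
For $k=2$ we get a cubic fourfold, in an eightfold with the polarisation type of those in \cite{LLSvS}.

\begin{remark}\label{rem:noinv}
Suppose that $\NS(X_t)=\ZZ h$. An antisymplectic involution of $X_t$ would fix $h$ and act as $-1$ on $h^\perp$. This isometry is integral only if $q(h)$ divides $2\operatorname{div}(h)$, that is, if $(4n-13)/g$ divides $2$. This happens only for $k=2$.
\end{remark}

\subsection{Peskine sixfolds}

Let $k=3$. We give a Peskine variety the scheme structure defined by the Pfaffians of size $8$ of the form $\tau(v,-,-)$ on $\CC^{10}/\CC v$.

\begin{lemma}\label{lem:peskine}
For small $t\neq0$, the sixfold $L_t\subset\PP^9$ is a Peskine variety, and so are its small deformations.
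\end{lemma}

\begin{proof}
Let $L$ be one of these sixfolds, with ideal sheaf $I$, and put $R_j=H^0(\cO_L(j))$. By \eqref{eq:sections}, the spaces $R_0,\dots,R_3$ have dimensions $1,10,56,220$. The spaces $\Sym^jR_1$ have dimensions $1,10,55,220$. For $L_0$, the map $\Sym^3R_1\to R_3$ is the Hermite--Hadamard--Howe endomorphism of $\Sym^3\Sym^3\CC^3$, which is an isomorphism; see \cite[Section 7]{Lan} and \cite{MN}. The same therefore holds for $L$. By Kodaira vanishing and Serre duality, the only non-zero groups $H^i(I(3-p))$ with $0\leqslant p\leqslant9$ are
\[
H^1(I(2))\cong\CC,\qquad H^7(I(3-p))\cong R_{p-6}^\vee\quad(6\leqslant p\leqslant9).
\]

Beilinson's spectral sequence $E_1^{-p,i}=H^i(I(3-p))\otimes\Omega^p(p)$ for $I(3)$ thus consists of $\Omega^1(1)$ in position $(-1,1)$, and of the following complex in row $7$:
\[
R_3^\vee\otimes\Omega^9(9)\to R_2^\vee\otimes\Omega^8(8)\to R_1^\vee\otimes\Omega^7(7)\to\Omega^6(6).
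\]
It surjects onto the analogous complex formed with $\Sym^jR_1$ in place of $R_j$, and the kernel is a single copy of $\Omega^8(8)\cong T_{\PP^9}(-2)$. The latter complex is the Beilinson complex of $\cO(-4)$. Its only cohomology is therefore $\cO(-4)$, at the left end. Convergence of the spectral sequence now gives an exact sequence
\[
0\to\cO(-4)\to T_{\PP^9}(-2)\xrightarrow{\ \psi\ }\Omega^1(1)\to I(3)\to0.
\]

By the Euler sequences, $\psi$ is given by a trilinear form $\tau(v,u,u')$ which vanishes for $u=v$ and for $u'=v$. Thus $\tau$ is a trivector. Away from $L$, the map $\psi$ has rank $8$. Near a point of $L$, it is the sum of a non-degenerate form of rank $6$ and a skew-symmetric $3\times3$ matrix, which is a minimal presentation of the complete intersection ideal $I$. Comparing with the Koszul presentation, we see that its entries generate $I$. They also generate the ideal of Pfaffians.
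\end{proof}

To see that we obtain the general Peskine sixfold, we recover the branch sextic from the family $\cL$. Along the stratum
\[
\Sigma=\{2y+y'\mid y\neq y'\}\cong Y^2\setminus\Delta
\]
the variety $L_0$ has transversal $A_1$-singularities. The transversal cone is $T_yY/\pm1\subset\Sym^2T_yY$, and its equation is the determinant. So the sheaf $\cT^1$ of local first order deformations is, along $\Sigma$, the pull-back of $\omega_Y^{-2}$ from the first factor; compare \cite{Fan}. Let $\mathcal N$ be the normal sheaf of $L_0\subset\PP^9$. We get a linear map
\[
\phi\colon H^0(L_0,\mathcal N)\to H^0(\Sigma,\cT^1)=H^0(\PP^2,\cO(6))\cong\CC^{28}.
\]

\begin{lemma}\label{lem:sextic}
The kernel of $\phi$ is the tangent space to the $\PGL_{10}$-orbit of $[L_0]$ in the Hilbert scheme, and this orbit has dimension at least $91$. Near a general point of $\Sigma$, the deformation $\cL$ is trivial modulo $t^2$. Its class in $\cT^1$ at the next order is a fixed non-zero multiple of the equation of the branch sextic.
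\end{lemma}

\begin{proof}
Let $U\subset L_0$ be the complement of the triple points. The tangent sheaf of $L_0$ is the invariant direct image of $T_{Y^3}$, and the small diagonal has codimension $4$ in $Y^3$. Hence $H^0(L_0,T_{L_0})=\mathfrak{sl}_3$ and $H^1(U,T_{L_0})=0$. The first equality bounds the dimension of the stabiliser by $8$. The second one, together with
\[
0\to T_{L_0}\to T_{\PP^9}|_{L_0}\to\mathcal N\to\cT^1\to0,
\]
shows that every element of $\ker\phi$ lifts to $H^0(U,T_{\PP^9}|_U)=H^0(L_0,T_{\PP^9}|_{L_0})$. By the Euler sequence and \eqref{eq:sections}, this space is $\mathfrak{pgl}_{10}$.

At a general point of $\Sigma$, the Lagrangian of the model is the product of $\cU_2\cong\bar\cC_2$ and a smooth factor. In $\bar\cC_2$, the commutator $[A,B]$ has eigenvalues $\pm\nu$. So the traceless parts $A_0$ and $B_0$ satisfy
\[
\tr(A_0B_0)^2-\tr(A_0^2)\tr(B_0^2)=c\,\nu^2
\]
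with a universal constant $c\neq0$. This is the equation of the deformed transversal cone. Its class is a fixed non-zero multiple of $t^2(\partial_x\wedge\partial_y)^2=t^2\sigma_S^{-2}$. Finally, $\sigma_S^{-2}\in H^0(Y,\omega_Y^{-2})$ is an equation of the branch curve.
\end{proof}

\begin{theorem}\label{thm:peskine}
The general Peskine sixfold is a Lagrangian submanifold of a hyperk\"ahler manifold of $K3^{[6]}$-type with a polarisation of square $110$ and divisibility $10$.
\end{theorem}

\begin{proof}
The Peskine varieties of codimension $3$ form a flat family over an open subset of $\PP(\bigwedge^3\CC^{10})=\PP^{119}$. So their locus $\cP$ in the Hilbert scheme of $\PP^9$ is irreducible of dimension at most $119$. The smooth ones which embed as in the statement form a countable union of $\PGL_{10}$-invariant constructible subsets $\cQ_a\subset\cP$. It suffices to show that one of them has dimension at least $119$.

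For each smooth sextic, Theorem \ref{thm:lagr} gives an arc $t\mapsto[L_t]$ through $[L_0]$. By Theorem \ref{thm:fano} and Lemma \ref{lem:peskine}, uncountably many of its points lie in a single $\cQ_a$. The whole arc then lies in the closure of $\cQ_a$. One index $a$ occurs for a Zariski dense set of sextics; let $\cQ$ be the corresponding closure.

Embed the Hilbert scheme equivariantly into a Grassmannian, and intersect it with a local slice transversal to the orbit of $[L_0]$. Call the intersection $W$. Near $[L_0]$, the variety $\cQ$ is the product of the orbit and $\cQ\cap W$. By Lemma \ref{lem:sextic}, the map $\phi$ is injective on the tangent space of $W$.

We move each arc into $\cQ\cap W$ by a family of projective transformations which is the identity at $t=0$. By the same lemma, the linear term of the arc then vanishes, and $\phi$ sends its quadratic term to a non-zero multiple of the sextic. This term lies in the tangent cone of $\cQ\cap W$. The tangent cone therefore has dense image in $\CC^{28}$, and $\dim\cQ\geqslant91+28=119$.
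\end{proof}

\begin{remark}
Our construction is by deformation, and it gives no projective model of the twelvefold in terms of the trivector. For $k=2$, such a model comes from twisted cubics \cite{LLSvS}. We do not know an analogous description for $k\geqslant3$, nor equations for $L_t$ when $k\geqslant4$.
\end{remark}

\end{document}
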